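# COMPLETE INTERSECTIONS UP TO INTEGRAL CLOSURE AND AN OKA PRINCIPLE FOR NOETHER NORMALIZATION

Claude

*Autonomous unpublished manuscript*

MSC classification: 32Q56, 32C30 (*Primary*); 13B22, 32A27, 32U35 (*Secondary*)

**Abstract**

Berenstein and Yger extended residue calculus and Green currents to ideals which are not complete intersections. Their arguments replace the generators by fewer functions with the same integral closure, which they do locally or at generic points. We determine when this can be done in the large on a Stein manifold, up to powers. The answer comes from the following Oka principle.

*Let $P\to X$ be a proper holomorphic map to a Stein space, and let $L_1,\dots,L_m$ be relatively ample line bundles. Some powers of the $L_i$ have holomorphic sections without common zero over any given compact subset of $X$ if and only if $c_1(L_1)\cdots c_1(L_m)=0$ in $H^{2m}(P,\mathbf Q)$.*

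This gives the exact obstruction to Noether normalization in families. It also gives a topological formula for the number of generators of an ideal up to powers and integral closure, and global Green currents of complete intersection type.

## 0. Introduction.

Let $f_1,\dots,f_s$ generate an ideal sheaf $\mathcal I$ on a complex manifold $X$, with zero set $Z$ of codimension $d$. By a classical theorem of Northcott and Rees [NR], near a point of $Z$ there are holomorphic functions $g_1,\dots,g_m$ such that

$$C^{-1}|f|^k\le |g|\le C|f|^k \tag{0.1}$$

for some $k\ge1$, exactly when $m$ is at least the analytic spread of $\mathcal I$ at that point. If $m=d$, the calculus of complete intersections applies. The integration current $\delta_Z$, with Hilbert–Samuel multiplicities, is then given by

$$\delta_Z(\varphi)=k^{-d}\,\mathrm{Res}\begin{bmatrix}\varphi\wedge dg_1\wedge\dots\wedge dg_d\\ g_1,\dots,g_d\end{bmatrix},\qquad \delta_Z=\big(dd^c\,k^{-1}\log|g|^2\big)^d. \tag{0.2}$$

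Here the residue symbol is the Coleff–Herrera current [CH], and $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

Berenstein and Yger use this reduction at a single point in their study of the Jacobian, and at generic points in their construction of $\delta_Z$ ([BY], Theorems 2.2 and 3.1 of the preprint version). Their conjecture on the Jacobian has since been settled; see [Hi]. The other half of their paper shows how much is lost when (0.2) is not available in the large. The Green current of a complete intersection is an elementary expression, while the general one requires integration over a product space. We take up the underlying question: how many functions are needed in (0.1) on a large compact set, and when do $d$ suffice?

On a Stein manifold the answer is topological. Let $\tau$ be the class of the exceptional divisor in the rational cohomology of the normalized blow-up of $\mathcal I$. We prove that *(0.1) can be solved with $m$ functions on every compact set if and only if $\tau^m=0$* (Theorem 2.1). The ideal is arbitrary. For a closed submanifold $Z$ of $\mathbf C^n$, the least such $m$ is

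$$\operatorname{codim}Z+\max\{j:\ c_j(TZ)\ne0\ \text{in }H^{2j}(Z,\mathbf Q)\}. \tag{0.3}$$

These statements follow from the theorem quoted in the abstract (Theorem 1.2), which belongs to two lines of earlier work.

The first is Noether normalization over a base. Gabber, Liu and Lorenzini [GLL], and Chinburg, Moret-Bailly, Pappas and Taylor [CMPT], construct finite maps from projective families to $\mathbf P^r_R$ when the finite covers of $\operatorname{Spec}R$ have torsion Picard groups. This covers semilocal rings and rings of integers. The conclusion already fails over $\mathbf Q[t]$ and $\mathbf Z[t]$ [BE]. Corollary 2.1 gives a necessary and sufficient condition for an individual family over a Stein base of any dimension.

The second is the Oka principle of Grauert [Gra] and Gromov [Gro], applied to generators of ideals by Forster and Ramspott [FR] (see also [Fo], and [ADG, §4] for spaces of generating sections). Gromov's theorem allows one to avoid algebraic sets of codimension at least two. To find $r+1$ forms without common zero on an $r$-dimensional fibre, one has to avoid a hypersurface, the zero set of the resultant. For a blow-up, the fibres may moreover change dimension. We know of no earlier Oka principle covering this situation.

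Our proof changes one section at a time and raises its degree at each change. The section being changed is a unit on the common zeros of the others, so each change is an additive Cousin problem on that set. Choosing a section as a unit on the zeros of the others is also the last step in [GLL] and [CMPT]. The new point is that such choices can be iterated, with approximation, so as to follow a homotopy. We also use Oka's device of lifting to a convex set in more variables. This occupies Section 1.

Section 2 contains the algebraic consequences. In Section 3 we show that, when $\tau^d=0$, there is a plurisubharmonic function $u=\log|f|^2+O(1)$ on the whole of $X$, smooth off $Z$, with $(dd^cu)^d=\delta_Z$. The holomorphic functions themselves are obtained on compact sets only, with an exponent depending on the compact set. In Theorem 1.2 this restriction cannot be removed (Remark 1.1).

## 1. Hypersurfaces without common points.

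Complex spaces are reduced, finite dimensional and countable at infinity. Let $\pi:P\to X$ be a proper holomorphic map, with $X$ Stein. For $V\subset P$ and $K\subset X$ we write $V_K=V\cap\pi^{-1}(K)$. Functions on $X$ are also viewed as functions on $P$. A line bundle $L$ is *relatively ample* if, over every relatively compact open set $U$, the sections of a power of $L$ embed $P_U$ in some $U\times\mathbf P^M$. All line bundles carry fixed continuous Hermitian metrics.

We use two standard consequences of Grauert's coherence theorem and of Cartan's Theorems A and B ([GR], and [BaS, Chapters III and IV]).

**(S)** Let $L$ be relatively ample, let $V\subset P$ be a closed analytic set, and let $X'\Subset X$. For all large $k$ and every Stein open set $U\subset X'$, the restriction $H^0(P_U,L^k)\to H^0(V_U,L^k)$ is onto. Both spaces are Fréchet for locally uniform convergence.

**(R)** Let $\mathcal F$ be a coherent subsheaf of a line bundle on $P$, and let $K$ be compact and $\mathcal O(X)$-convex. Every section of $\mathcal F$ near $P_K$ is a uniform limit on $P_K$ of global sections of $\mathcal F$.

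The first is the relative Serre vanishing theorem. For the second, write the section as a combination of global generators of $\pi_*\mathcal F$ near $K$, and apply the Oka–Weil theorem to the coefficients.

Fix relatively ample line bundles $L_1,\dots,L_m$. A *system over* a compact set $K$ is a tuple $s=(s_1,\dots,s_m)$ of continuous sections of positive powers $L_i^{k_i}$ on $P_K$, without common zero. It is *holomorphic* if the $s_i$ extend holomorphically to a neighborhood of $P_K$. We set

$$\rho_i(s)=|s_i|^{1/k_i}.$$

Two systems are *equivalent* if, after raising their components to suitable powers, they are homotopic through systems.

Raising a component to a power changes neither the equivalence class nor the $\rho_i$. A sufficiently small uniform perturbation keeps the class and changes the $\rho_i$ as little as we wish. We use these facts without comment. We also use the homotopy extension property: if $K\subset K'$ and a system $f$ over $K$ is equivalent to the restriction of a system $s$ over $K'$, then a power of $f$ extends to a system equivalent to $s$.

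In the next four lemmas, the base is a convex open set $\Omega\subset\mathbf C^N$.

**Lemma 1.1.** *Let $A,B$ be compact subsets of $\Omega$ such that $A$ and $Q=A\cup B$ are polynomially convex. Let $V$ be a closed analytic subset of a neighborhood of $P_Q$, and let $\varphi,\psi$ be holomorphic sections near $P_Q$ of a relatively ample bundle $L$. Suppose that $\psi=\varphi e^h$ on a neighborhood of $V_{A\cap B}$ in $V$, with $h$ holomorphic.*

*Then there is $k\geq1$ with the following property. For every $\epsilon>0$ there are a holomorphic section $f$ of $L^k$ near $P_Q$, and continuous functions $a$ on $V_A$ and $b$ on $V_B$, such that*

$$|f-\psi^k|<\epsilon\ \text{ on }P_A,\qquad f=\psi^ke^a\ \text{ and }\ |a|<1\ \text{ on }V_A,$$

$$f=\varphi^ke^b\ \text{ on }V_B,\qquad b=a+kh\ \text{ on }V_{A\cap B}.$$

**Proof.** Choose open neighborhoods $A_1,B_1$ of $A,B$ such that $h$ is defined over $A_1\cap B_1$. After intersecting them with a small Stein neighborhood of $Q$, we may assume that $U=A_1\cup B_1$ is Stein, and that $V,\varphi,\psi$ are defined over a neighborhood of the compact set $\overline U$. Fix $k$ as in (S), for $V$ and $U$. Choose a Stein open set $A_2$ and a polynomially convex compact set $A_3$ with $A\subset A_2\subset A_3\subset A_1$.

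Since $H^1(U,\pi_*\mathcal O_V)=0$, we can write $h=b_0-a_0$ with $a_0\in\mathcal O(V_{A_1})$ and $b_0\in\mathcal O(V_{B_1})$. By (R), applied to $V_U\to U$, there are $p_\nu\in\mathcal O(V_U)$ such that $a_\nu=a_0-p_\nu$ tends to $0$ uniformly on $V_{A_3}$. Put $b_\nu=b_0-p_\nu$. The sections $\psi e^{a_\nu}$ and $\varphi e^{b_\nu}$ glue to a holomorphic section $s_\nu$ of $L$ on $V_U$.

Extend $s_\nu^k$ to a section $F_\nu$ on $P_U$. By the open mapping theorem, the sections $s_\nu^k-\psi^k$ on $V_{A_2}$ have extensions $r_\nu$ to $P_{A_2}$ which tend to $0$. The section $\psi^k+r_\nu-F_\nu$ vanishes on $V_{A_2}$. By (R), it is within $\epsilon/2$ on $P_A$ of a section $G_\nu$ on $P_U$ which vanishes on $V_U$. For large $\nu$, take $f=F_\nu+G_\nu$, $a=ka_\nu$ and $b=kb_\nu$. $\quad\diamondsuit$

The lemma gives no bound for $f$ over $B$. None will be needed, since the zeros on $V_B$ are preserved exactly. This allows us to eliminate a real parameter.

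**Lemma 1.2.** *Let $K\subset Q\subset\Omega$ be compact, and let $\lambda:Q\to I=[\alpha,\beta]$ be continuous. Assume that $K\cup\{z\in Q:\lambda(z)\ge t\}$ is polynomially convex for every $t\in I$. Let $\psi_i^t$ be holomorphic sections of $L_i$ on $P$, depending continuously on $t\in I$. Assume that $\psi_1^t(p),\dots,\psi_m^t(p)$ are not all zero whenever $p\in P_Q$ and $t=\lambda(p)$, and whenever $p\in P_K$ and $t\in I$.*

*Then for every $\epsilon>0$ there is a holomorphic system $f$ over $Q$ which is equivalent to the system $\psi^\lambda:p\mapsto\psi^{\lambda(p)}(p)$ and satisfies $\big|\rho_i(f)-|\psi_i^\beta|\big|<\epsilon$ on $P_K$ for all $i$.*

**Proof.** Choose $0<\eta<\epsilon$ such that

$$\max_i|\psi_i^t(p)|\ge3\eta \tag{1.1}$$

for all the pairs $(p,t)$ in the hypothesis. Choose $\alpha=t_0<\dots<t_J=\beta$ such that $|\psi_i^t-\psi_i^{t'}|\le\eta$ on $P_Q$ whenever $t,t'$ lie in the same interval $[t_j,t_{j+1}]$. Put

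$$A_j=K\cup\{z\in Q:\lambda(z)\ge t_j\},\qquad B_j=\{z\in Q:\lambda(z)\le t_j\}.$$

Note that $Q=A_0$ is polynomially convex.

During stage $j$ we have holomorphic sections $f_i$ of $L_i^{k_i}$ near $P_Q$, and times $\theta_i\in\{t_j,t_{j+1}\}$, such that

$$|f_i-(\psi_i^{\theta_i})^{k_i}|<\eta^{k_i}\quad\text{over }A_j, \tag{1.2}$$

$$f_1,\dots,f_m\ \text{ have no common zero over }B_j. \tag{1.3}$$

We start with $j=0$, $\theta_i=\alpha$, $k_i=1$ and $f_i=\psi_i^\alpha$.

Suppose that $\theta_i=t_j$ for some $i$. We shall advance this time to $t_{j+1}$. Let $V=\{f_l=0\text{ for all }l\ne i\}$. On $V_{A_j\cap B_j}$, (1.2) gives $|\psi_l^{\theta_l}|<\eta$, and hence $|\psi_l^{t_j}|<2\eta$, for $l\neq i$. At these points (1.1) applies with $t=t_j$, so $|\psi_i^{t_j}|\ge3\eta$. Therefore, with Log the principal branch, the function

$$h=k_i\operatorname{Log}\frac{\psi_i^{t_{j+1}}}{\psi_i^{t_j}}-\operatorname{Log}\frac{f_i}{(\psi_i^{t_j})^{k_i}}$$

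is holomorphic near $V_{A_j\cap B_j}$, and $(\psi_i^{t_{j+1}})^{k_i}=f_ie^h$ there.

Apply Lemma 1.1 to $A_j$, $B_j$ and $L_i^{k_i}$, with $\varphi=f_i$ and $\psi=(\psi_i^{t_{j+1}})^{k_i}$. It first provides $k$. We then ask for accuracy $\eta^{kk_i}$, and obtain a section $f_i'$ and functions $a,b$. Replace $(f_i,k_i,\theta_i)$ by $(f_i',kk_i,t_{j+1})$. Condition (1.2) holds by construction. Condition (1.3) holds because $f_i'=f_i^ke^b$ on $V_{B_j}$.

After $m$ such exchanges, all the times equal $t_{j+1}$. At a common zero of the $f_i$ with $t_j\le\lambda\le t_{j+1}$, (1.2) would give $|\psi_i^\lambda|<2\eta$ for all $i$, contrary to (1.1). Thus (1.2) and (1.3) hold for $j+1$. At the end we have a holomorphic system over $B_J=Q$. The estimate on $P_K$ follows from (1.2) and the inequality $|x^{1/k}-y^{1/k}|\le|x-y|^{1/k}$ for $x,y\ge0$.

It remains to follow the equivalence class. At each moment put $\mu_i=\max(\lambda,\theta_i)$ and

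$$\sigma_i=f_i+(\psi_i^{\mu_i})^{k_i}-(\psi_i^{\theta_i})^{k_i}.$$

Over $B_j$ we have $\sigma_i=f_i$. Where $\lambda\ge t_j$ we have

$$|\sigma_i-(\psi_i^{\mu_i})^{k_i}|<\eta^{k_i},\qquad|\psi_i^{\mu_i}-\psi_i^\lambda|\le\eta. \tag{1.4}$$

Hence $\sigma$ is a system over $Q$. It equals $\psi^\lambda$ at the beginning and $f$ at the end.

Consider an exchange, which replaces $\sigma_i$ by $\sigma_i'$, and let $W=\{\sigma_l=0\text{ for all }l\ne i\}\subset P_Q$. On $W\cap\{\lambda\ge t_j\}$, (1.1) and (1.4) give $|\psi_i^\lambda|\ge3\eta$. On this set,

$$\Lambda=k_i\operatorname{Log}\frac{\psi_i^{\mu_i}}{\psi_i^\lambda}+\operatorname{Log}\frac{\sigma_i}{(\psi_i^{\mu_i})^{k_i}}$$

is a continuous logarithm of $\sigma_i/(\psi_i^\lambda)^{k_i}$. Let $\Lambda'$ be the same expression after the exchange. Then $\Lambda'-k\Lambda$ is a logarithm of $\sigma_i'/\sigma_i^k$ on $W\cap\{\lambda\ge t_j\}$, and $b$ is one on $W_{B_j}=V_{B_j}$. Where $\lambda=t_j$ they agree: since $|a|<1$, we have $\Lambda'-k\Lambda=kh+a=b$.

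Thus $\sigma_i'=\sigma_i^ke^c$ on $W$ for a continuous function $c$, which we extend to $P_Q$. Deform $\sigma_i^k$ through $\sigma_i^ke^{rc}$, $0\le r\le1$, and then linearly to $\sigma_i'$. No zero appears on $W$, so the exchange preserves the class of $\sigma$. $\quad\diamondsuit$

We next make a continuous system holomorphic along the fibres. (For related comparisons of holomorphic and continuous sections on a fixed projective manifold, see [Au].)

Let $Q\subset\Omega$ be compact, convex and semialgebraic. After shrinking $\Omega$ and replacing the $L_i$ by powers, finitely many sections of each $L_i$ embed $P$ in $\Omega\times\mathbf P^M$. The forms of degree $k$ in these sections then *interpolate at $n$ points* as soon as $k\ge n-1$: they take arbitrary values at any $n$ distinct points of a fibre. The set $P_Q$ is compact and subanalytic. A section is called subanalytic if it is so in local holomorphic frames. We use the dimension theory and the uniform finiteness theorem for globally subanalytic sets [DM].

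**Lemma 1.3.** *Let $Y\subset P_Q$ be compact and subanalytic, with fibres of real dimension at most $p$, where $p\ge2$. Let $s$ be a continuous subanalytic section of a line bundle. Let $E$ be a finite dimensional space of holomorphic sections of this bundle which interpolates at $n=2N+1$ points. For $e$ in a dense subset of $E$, every fibre of $Y\cap\{s+e=0\}$ has real dimension at most $p-2$.*

**Proof.** All dimensions are real. Let $\Gamma$ be the set of $(z,y_1,\dots,y_n,e)$ such that $y_1,\dots,y_n$ are distinct zeros of $s+e$ in $Y_z$. By interpolation,

$$\dim\Gamma\le2N+np+\dim E-2n.$$

If the conclusion fails for $e$, some fibre of $Y\cap\{s+e=0\}$ has dimension at least $p-1\ge1$. The fibre of $\Gamma$ over $e$ then has dimension at least $n(p-1)$. The set of such $e$ therefore has dimension at most $\dim E+2N-n<\dim E$. $\quad\diamondsuit$

**Lemma 1.4.** *Let $K\subset Q$ be compact, convex and semialgebraic, and let $s$ be a system over $Q$ which is holomorphic over $K$. There is an equivalent system, with the $\rho_i$ changed arbitrarily little on $P_K$, whose components are finite sums $\sum\chi_ae_a$. Here the $e_a$ are holomorphic sections on $P$, and the $\chi_a$ are continuous functions on $Q$ which are constant on $K$.*

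**Proof.** The fibres over $Q$ have complex dimension less than $m$. Indeed, the existence of $s$ makes the Euler class $\prod k_ic_1(L_i)$ vanish on $P_Q$, while this class has positive degree on an $m$-dimensional subvariety of a fibre.

By (R), the Stone–Weierstrass theorem and a semialgebraic cut-off, we may assume that each $s_i$ is subanalytic and agrees over $K$ with a holomorphic section $F_i$ on $P$. We treat the indices one after another. Taking powers and adding holomorphic sections preserve these two properties. They also preserve the required form for the components already treated.

To treat the index $i$, raise the other components to high powers, and perturb them successively by small holomorphic sections given by Lemma 1.3. After these $m-1$ perturbations, the compact subanalytic set

$$V=\{p\in P_Q:\ s_l(p)=0\text{ for all }l\ne i\}$$

has finite fibres. Their cardinalities are bounded by some integer $k\ge1$. The section $s_i$ has no zero on $V$.

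For each $z\in Q\setminus K$, interpolation gives a holomorphic section $e_z$ equal to $s_i^k$ on $V_z$. Since $V$ is compact, the inequality

$$|e_z-s_i^k|<|s_i^k| \tag{1.5}$$

holds on $V$ over a neighborhood of $z$, which we take disjoint from $K$. The section $F_i^k$ satisfies the same inequality over a neighborhood of $K$.

Combine finitely many of these sections by a semialgebraic partition of unity on $Q$. The result $s_i'$ has the required form, equals $F_i^k$ over $K$, and satisfies (1.5) on all of $V$. The segment from $s_i^k$ to $s_i'$ has no zero on $V$, so replacing $s_i$ by $s_i'$ gives an equivalent system. $\quad\diamondsuit$

We return to an arbitrary Stein base $X$.

**Theorem 1.1.** *Let $K\subset K'$ be compact $\mathcal O(X)$-convex sets, with $K$ possibly empty. Let $s$ be a system over $K'$ which is holomorphic over $K$, and let $\epsilon>0$. There are holomorphic sections $f_i$ on $P$ of powers of the $L_i$ which form a system over $K'$ equivalent to $s$, and such that $|\rho_i(f)-\rho_i(s)|<\epsilon$ on $P_K$ for all $i$.*

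**Proof.** By (R), it is enough to find such sections near $P_{K'}$.

Suppose first that the base is a convex open set $\Omega\subset\mathbf C^N$, that $K'=Q$ is convex and semialgebraic, and that $K=Q\cap\{\xi_1\ge0\}$. Here $\xi_1,\dots,\xi_{2N}$ are real affine coordinates on $\mathbf C^N$. Choose a compact interval $I$ containing their values on $Q$. For $0\le j\le2N$ define subsets of $\Omega\times\mathbf C^j$ by

$$\Gamma_j=\{(z,\xi_1(z),\dots,\xi_j(z)):z\in Q\},\qquad K_j=K\times I^j,\qquad Q_j=\Gamma_j\cup K_j.$$

Over $\Omega\times\mathbf C^j$ we use the family $P\times\mathbf C^j$. The new variables are denoted by $w$.

We recall three facts [St].

- The union of two disjoint compact convex sets is polynomially convex.
- A compact subset of $\mathbf C^N\times\mathbf R^j$ is polynomially convex if all its slices $\{w=\text{const}\}$ are.
- A continuous function on such a set is a uniform limit of polynomials if this is true on each slice.

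For $j\ge1$, a slice of $Q_j$ over $w\in I^j$ is the union of $K$ and a convex subset of $Q\cap\{\xi_1=w_1\}$. This convex set lies in $K$ if $w_1\ge0$, and misses $K$ if $w_1<0$. Thus $Q_j$ is polynomially convex. For $1\le j<2N$, the same argument applies to

$$K_j\cup\big(Q_j\cap\{\xi_{j+1}(z)\ge t\}\big). \tag{1.6}$$

For $j=0$, both $Q_0=Q$ and the set (1.6) are convex.

By descending induction on $j$, we construct holomorphic systems $f^{(j)}$ over $Q_j$ with two properties. The restriction of $f^{(j)}$ to $\Gamma_j\cong Q$ is equivalent to $s$. Over $K_j$, the functions $\rho_i(f^{(j)})$ are as close as we wish to $\rho_i(s)$.

Put $s$ in the form given by Lemma 1.4. A slice of $Q_{2N}$ consists of $K$ and at most one further point. Hence the functions $\chi_a(z)$, which are constant on $K$, are uniform limits on $Q_{2N}$ of polynomials in $(z,w)$. Substituting such polynomials gives $f^{(2N)}$.

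Given $f^{(j)}$, we may assume by (R) that its components are holomorphic on $P\times\mathbf C^j$. Apply Lemma 1.2 to $K_{j-1}\subset Q_{j-1}$, with

$$\lambda=\xi_j(z),\qquad\psi^t=f^{(j)}|_{w_j=t},$$

and with the $L_i$ replaced by the appropriate powers. The convexity hypothesis is that of (1.6). The nonvanishing hypothesis holds by the definition of $Q_j$. Over $\Gamma_{j-1}$, the system $\psi^\lambda$ is the restriction of $f^{(j)}$ to $\Gamma_j$. The lemma therefore gives $f^{(j-1)}$. The system $f^{(0)}$ settles the special case.

In the general case, after a small perturbation, $s$ extends to a system over a neighborhood $U'$ of $K'$ which is holomorphic over a neighborhood $U$ of $K$. Choose an analytic polyhedron $W$ with $K'\subset W\Subset U'$. Its defining functions give a proper map $\gamma'$ from $W$ to a polydisc $\Omega'$, and $\gamma'(K')$ lies in a smaller closed polydisc $Q'$.

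Since $K$ is $\mathcal O(X)$-convex, there are $\gamma_1,\dots,\gamma_b\in\mathcal O(X)$ of modulus less than $1$ on $K$ such that $\max|\gamma_l|>2$ on the compact set $\gamma'^{-1}(Q')\setminus U$. The map $(\gamma',\gamma_1,\dots,\gamma_b)$ from $W$ to $\Omega=\Omega'\times\mathbf C^b$ is proper and finite. Hence $P_W\to\Omega$ is proper, and the $L_i$ are still relatively ample.

For this family, $s$ is a system over $Q'\times[-R,R]^{2b}$ which is holomorphic over $Q'\times[-1,1]^{2b}$. We take $R$ so large that the first set contains the image of $K'$. We pass from the small box to the large one by moving one face at a time. At each move we apply the special case, and then the homotopy extension property. $\quad\diamondsuit$

A Hermitian metric on a line bundle is *flat* if the bundle has local holomorphic frames of norm one.

**Theorem 1.2.** *Let $\pi:P\to X$ be a proper holomorphic map to a Stein space, and let $L_1,\dots,L_m$ be relatively ample. The following are equivalent.*

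*(a) $c_1(L_1)\cdots c_1(L_m)=0$ in $H^{2m}(P,\mathbf Q)$.*

*(b) For every compact $K\subset X$ there are $k\ge1$ and $f_i\in H^0(P,L_i^k)$, $1\le i\le m$, without common zero on $P_K$.*

*(c) There are continuous functions $\rho_1,\dots,\rho_m\ge0$ on $P$, without common zero, such that the metric $|\cdot|/\rho_i$ on $L_i$ is flat on $O_i=\{\rho_i>0\}$.*

**Proof.** Under (b), the product of the Chern classes vanishes rationally on every $P_K$. It therefore vanishes on every homology class, which gives (a). Under (c), the real class $c_1(L_i)$ comes from $H^2(P,O_i;\mathbf R)$. The product then comes from $H^{2m}(P,\bigcup O_i;\mathbf R)=0$, which again gives (a).

Assume (a). Let $S_n$ be the sphere bundle $\{\max|v_i|=1\}$ in $\bigoplus L_i^{n!}$. Raising each $v_i$ to the power $n+1$ defines a bundle map $S_n\to S_{n+1}$ of degree $(n+1)^m$ on the fibres. Let $S_\infty$ be the fibrewise mapping telescope of these maps.

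This is a fibre bundle whose structure group is a torus and whose fibre is the rationalization of $S^{2m-1}$. By Serre's finiteness theorem, the fibre is a $K(\mathbf Q,2m-1)$; see [Su]. The space $P$ is triangulable. The only obstruction to a section of $S_\infty$ is thus the rational Euler class of $\bigoplus L_i$, which is zero. Fix a section.

Let $K_1\subset K_2\subset\cdots$ be an exhaustion of $X$ by compact $\mathcal O(X)$-convex sets. Over $K_n$, the section lies in a finite part of the telescope. Pushing it to the end of that part gives a system $\sigma^{(n)}$ over $K_n$. The restriction of $\sigma^{(n+1)}$ to $K_n$ is equivalent to $\sigma^{(n)}$.

Theorem 1.1 and the homotopy extension property now give, inductively, tuples $f^{(n)}$ of holomorphic sections on $P$ such that $f^{(n)}$ is a system over $K_n$ equivalent to $\sigma^{(n)}$, and

$$|\rho_i(f^{(n+1)})-\rho_i(f^{(n)})|<2^{-n-1}\min(1,\kappa_1,\dots,\kappa_n)\quad\text{on }P_{K_n}.$$

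Here $\kappa_j>0$ is a lower bound for $\max_i\rho_i(f^{(j)})$ on $P_{K_j}$. Passing to a common exponent, we obtain (b).

The functions $\rho_i(f^{(n)})$ converge locally uniformly to continuous functions $\rho_i$, and $\max_i\rho_i\ge\kappa_j/2$ on $P_{K_j}$. Take a contractible open set $O\Subset O_i$ with a holomorphic frame $e$ of $L_i$. For large $n$ we can write $f_i^{(n)}=(\exp(h_n)\,e)^{k_n}$ on $O$, with $h_n$ holomorphic.

The real parts of the $h_n$ converge to $\log(\rho_i/|e|)$. After adding imaginary constants, the $h_n$ converge locally uniformly, as one sees on a desingularization of $O$. If $h$ is their limit, the frame $\exp(h)\,e$ has norm $\rho_i$. This proves (c). $\quad\diamondsuit$

**Remark 1.1.** In (b), one cannot in general take $K=X$. Let $P=X$ be the disjoint union of the quotients of $SL_2(\mathbf C)$ by cyclic subgroups of order $j=2,3,\dots$, and let $L_1$ have order $j$ on the $j$-th quotient. Then (a) holds with $m=1$, but no power of $L_1$ is trivial. We do not know whether one can take $K=X$, with holomorphic sections, when the family is algebraic.

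## 2. Noether normalization and reductions of ideals.

We first take all the $L_i$ equal.

**Corollary 2.1.** *Let $P\to X$ be a proper holomorphic map to a Stein space, let $L$ be relatively ample, and let $r\ge0$. The following are equivalent.*

*(a) $c_1(L)^{r+1}=0$ in $H^{2r+2}(P,\mathbf Q)$.*

*(b) Over every open set $U\Subset X$, there are $r+1$ sections of a power of $L$ which define a finite map $P_U\to U\times\mathbf P^r$.*

*If $X$ is affine and the family and $L$ are algebraic, the sections can be chosen algebraic. They then define a finite morphism over a Zariski open set containing $U$.*

**Proof.** Sections without common zero define a proper map. A power of $L$ is both ample and trivial on its fibres, so the map is finite. The equivalence is therefore Theorem 1.2.

In the algebraic case, $\pi_*L^k$ is generated by algebraic sections. We approximate the coefficients by polynomials on $\overline U$. The common zeros of the resulting sections project onto a Zariski closed set which misses $U$. $\quad\diamondsuit$

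**Example.** Condition (a) holds for every smooth projective family of $r$-folds over a contractible Stein manifold, since $P$ has the homotopy type of a fibre.

It also holds, over any Stein manifold, for a family of $r$-dimensional abelian varieties with $L$ symmetric and trivial along the zero section. Indeed, multiplication by $2$ acts on $c_1(L)^{r+1}$ by $2^{2r+2}$. By the Leray spectral sequence, its eigenvalues on $H^*(P,\mathbf Q)$ are among $1,2,\dots,2^{2r}$.

Now let $X$ be a connected Stein manifold and $\mathcal I\ne0$ a coherent ideal sheaf. Let $P$ be the blow-up of $\mathcal I$, and $\widehat P$ its normalization. On each of them, $\mathcal I$ generates a relatively ample invertible sheaf $L$. Let $\tau_0\in H^2(P,\mathbf Q)$ and $\tau\in H^2(\widehat P,\mathbf Q)$ be the classes $-c_1(L)$ of the exceptional divisors. Near a given compact set, $f$ denotes a finite family of generators of $\mathcal I$. Condition (0.1) does not depend on this choice.

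**Theorem 2.1.** *Let $m\ge1$.*

*(i) One has $\tau^m=0$ if and only if, for every compact $K\subset X$, there are $k\ge1$ and $g_1,\dots,g_m\in\mathcal O(X)$ satisfying (0.1) near $K$.*

*(ii) One has $\tau_0^m=0$ if and only if the $g_j$ can moreover be chosen in $\mathcal I^k$, that is, so as to generate a reduction of $\mathcal I^k$ near $K$. If $X=\mathbf C^n$ and $\mathcal I$ is generated by polynomials, these $g_j$ can be taken to be polynomials.*

**Proof.** A section of $L^k=\mathcal I^k\mathcal O_{\widehat P}$ is a holomorphic function on $\widehat P$ which is locally $O(|f|^k)$. It descends to $X$ by Riemann's extension theorem. Conversely, since $\widehat P$ is normal, a holomorphic function $g=O(|f|^k)$ on an open subset of $X$ defines a section of $L^k$ over that set.

The norm of this section is comparable to $|g|/|f|^k$. By properness, (0.1) holds near $K$ exactly when the $g_j$ define sections of $L^k$ near $\widehat P_K$ without common zero. Thus (i) follows from Theorem 1.2.

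For (ii), elements of $\mathcal I^k$ define sections of $L^k$ on $P$ itself. Under (0.1) they have no common zero over $K$, so $\tau_0^m=0$.

Conversely, suppose that $\tau_0^m=0$. We may assume $K$ to be $\mathcal O(X)$-convex, and $f_1,\dots,f_s$ to be global sections of $\mathcal I$. Over a neighborhood of $K$, the space $P$ is the closure of the graph of $[f]$ in $X\times\mathbf P^{s-1}$. Take sections as in Theorem 1.2 (b). By (S), their high powers are restrictions of forms $\sum_{|\alpha|=k}c_{j\alpha}x^\alpha$ with coefficients holomorphic near $K$.

We approximate the $c_{j\alpha}$ on $K$ by elements of $\mathcal O(X)$, or by polynomials if $X=\mathbf C^n$. This creates no common zero on $P_K$. The functions $g_j=\sum c_{j\alpha}f^\alpha$ have the required properties. $\quad\diamondsuit$

**Remark 2.1.** Let $\ell(z)=1+\dim P_z$, which is the analytic spread of $\mathcal I_z$ when $z\in Z$. Let $d_\ell$ be the dimension of $\{z:\ell(z)\ge\ell\}$, for those $\ell\ge1$ for which this set is not empty. Then (ii) always applies with

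$$m=\max_\ell\big(\ell+\lfloor d_\ell/2\rfloor\big).$$

Indeed, the constructible sheaf $R^b\pi_*\mathbf Q$ is supported where $2\ell(z)-2\ge b$. On a Stein manifold it has no cohomology above the complex dimension of its support [KS, §10.3]. Hence $H^q(P,\mathbf Q)=0$ for $q>\max(2\ell-2+d_\ell)$. This is a bound of Forster–Ramspott type, with the analytic spread in place of the local number of generators.

For submanifolds, the obstruction can be computed.

**Proposition 2.1.** *Let $\mathcal I$ be the ideal of a nonempty closed submanifold $Z\subset X$ of pure codimension $d$, with normal bundle $N$.*

*(i) One has $\tau^d=0$ if and only if $[Z]=0$ in $H^{2d}(X,\mathbf Q)$ and $c(N)=1$ in $H^*(Z,\mathbf Q)$.*

*(ii) If $X=\mathbf C^n$, the least $m$ with $\tau^m=0$ is given by (0.3).*

**Proof.** Here $\widehat P=P$ is smooth. Its exceptional divisor is $E=\mathbf P(N)$, and $-\tau$ restricts to the class $\zeta$ of $\mathcal O_E(1)$. The ring $H^*(E)$ is free over $H^*(Z)$, with basis $1,\dots,\zeta^{d-1}$. Moreover [Fu, Chapter 3],

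$$\zeta^d+c_1(N)\zeta^{d-1}+\dots+c_d(N)=0,\qquad\sum_{j\ge0}\pi_*\zeta^{d-1+j}=c(N)^{-1}.$$

We also have the exact sequence of the blow-up,

$$H^q(X)\longrightarrow H^q(P)\oplus H^q(Z)\longrightarrow H^q(E). \tag{2.1}$$

The class $\zeta^d$ is zero exactly when $c(N)=1$. In that case (2.1) gives $\tau^d=\pi^*\gamma$ for some $\gamma$, and $\gamma=\pi_*\tau^d=\pm[Z]$. This proves (i).

If $X=\mathbf C^n$, then (2.1) shows that $\tau^m=0$ exactly when $\zeta^m=0$. The pairing $(x,y)\mapsto\pi_*(xy)$ on $H^*(E)$ is perfect over $H^*(Z)$. Hence $\zeta^m=0$ exactly when $\pi_*\zeta^{m+i}=0$ for all $i\ge0$. Since $c(N)^{-1}=c(TZ)$, this means that $c_j(TZ)=0$ for all $j>m-d$. $\quad\diamondsuit$

## 3. Green currents and King's formula without remainder.

We keep the notation of Theorem 2.1. Suppose that the zero set $Z$ of $\mathcal I$ is nonempty and has codimension $d$. Let $\delta_Z$ be the sum of its components of codimension $d$, counted with the Hilbert–Samuel multiplicities of $\mathcal I$.

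A plurisubharmonic function $u$ *has the singularities of $\mathcal I$* if $u-\log|f|^2$ is locally bounded. For such a function, the currents $u(dd^cu)^{d-1}$ and $(dd^cu)^d$ are well defined [De, Chapter III]. King's formula [Ki], in the form proved in [AW], reads

$$(dd^cu)^d=\delta_Z+\mathbf 1_{X\setminus Z}(dd^cu)^d. \tag{3.1}$$

For a complete intersection and $u=\log|f|^2$, the last term is zero, and $-u(dd^cu)^{d-1}$ is a Green current. In general the last term may be singular along $Z$. We now decide when it can be made to vanish.

**Theorem 3.1.** *Suppose that $\tau^d=0$. Then $Z$ has pure codimension $d$, and the following hold.*

*(i) Near every compact subset of $X$, the formulas (0.2) hold for some $k$ and some $g_1,\dots,g_d\in\mathcal O(X)$.*

*(ii) There is a plurisubharmonic function $u$ on the whole of $X$, smooth on $X\setminus Z$ and with the singularities of $\mathcal I$, such that $(dd^cu)^d=\delta_Z$. The current $G=-u(dd^cu)^{d-1}$ is smooth off $Z$ and satisfies $dd^cG+\delta_Z=0$.*

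*Conversely, suppose that $\widehat P$ is smooth, and that some plurisubharmonic function $u$ with the singularities of $\mathcal I$ satisfies $(dd^cu)^d=0$ off $Z$. Then $\tau^d=0$.*

**Proof.** Take $g_1,\dots,g_d$ as in Theorem 2.1. Near the compact set they define $Z$. Thus $Z$ has pure codimension $d$, and the $g_j$ form a regular sequence along $Z$.

By (0.1), the ideals $(g)$ and $\mathcal I^k$ have the same integral closure. The multiplicity of $(g)$ along each component is therefore $k^d$ times that of $\mathcal I$. Now (i) follows from the classical formulas for the complete intersection $(g)$ ([CH], [Ki]).

For (ii), take $\rho_1,\dots,\rho_d$ on $\widehat P$ as in Theorem 1.2 (c). Over $X\setminus Z$, the constant function $1$ is a frame $e$ of $L$, and $|e|$ is comparable to $1/|f|$ over compact subsets of $X$. Put

$$v_i=2\log(\rho_i/|e|).$$

The function $v_i$ is continuous from $X\setminus Z$ to $[-\infty,\infty)$, and it is pluriharmonic where it is finite. The difference $\max v_i-\log|f|^2$ is locally bounded on $X$.

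Let $M$ be a regularized maximum [De, Lemma I.5.18]. It is smooth, convex and nondecreasing in each variable, and it differs from the maximum by a bounded amount. It satisfies

$$M(t_1+c,\dots,t_d+c)=M(t)+c. \tag{3.2}$$

It does not depend on the variables which are sufficiently far below the largest one.

Set $u=M(v_1,\dots,v_d)$. Near any point of $X\setminus Z$, this involves only the $v_i$ which are finite at that point. Hence $u$ is smooth and plurisubharmonic off $Z$. It extends to a plurisubharmonic function on $X$ with the singularities of $\mathcal I$. Off $Z$ we have

$$dd^cu=\sum_{i,j}\frac{\partial^2M}{\partial t_i\partial t_j}\,dv_i\wedge d^cv_j.$$

By (3.2), the Hessian of $M$ annihilates $(1,\dots,1)$. Thus $dd^cu$ has rank at most $d-1$, and the last term of (3.1) is zero. This proves (ii).

For the converse, let $y$ be a local generator of $\mathcal I\mathcal O_{\widehat P}$. The function $u\circ\pi-\log|y|^2$ is locally bounded, and plurisubharmonic off the exceptional divisor, so it extends across that divisor. These functions are local potentials of a closed positive current $T$ in the class $c_1(L)=-\tau$.

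The Bedford–Taylor product $T^d$ represents $(-\tau)^d$, and it puts no mass on proper analytic subsets [BT]. By hypothesis it vanishes off the exceptional divisor. Hence $T^d=0$, and $\tau^d=0$. $\quad\diamondsuit$

Combining Theorem 3.1 with Theorem 2.1 and Proposition 2.1, we obtain a complete statement for submanifolds, with no restriction on the dimension or the codimension.

**Corollary 3.1.** *Let $Z$ be a nonempty closed submanifold of pure codimension $d$ in a connected Stein manifold $X$. The following are equivalent.*

*(a) The class $[Z]$ and the Chern classes $c_j(N)$, $j\ge1$, vanish in rational cohomology.*

*(b) For every compact set $K$ there are $k\ge1$ and $g_1,\dots,g_d\in\mathcal O(X)$ such that $|g|$ is comparable to $\operatorname{dist}(\cdot,Z)^k$ near $K$.*

*(c) The equation $(dd^cu)^d=\delta_Z$ has a plurisubharmonic solution on $X$ such that $u-2\log\operatorname{dist}(\cdot,Z)$ is locally bounded.*

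*(d) This equation has such a solution which is smooth off $Z$.*

## 4. References.

[ADG] S. An, Y.-H. Du, B. Guo, P.-C. Wang and S.-Y. Xie, Oka manifolds are ubiquitous, *preprint*, arXiv:2610.10493.

[Au] A. Aumonier, An h-principle for complements of discriminants, arXiv:2112.00326.

[AW] M. Andersson and E. Wulcan, Green functions, Segre numbers, and King's formula, Ann. Inst. Fourier 64 (2014), 2639–2657.

[BaS] C. Bănică and O. Stănăşilă, *Algebraic methods in the global theory of complex spaces*, Wiley, 1976.

[BE] J. Bruce and D. Erman, A probabilistic approach to systems of parameters and Noether normalization, arXiv:1604.01704.

[BT] E. Bedford and B. A. Taylor, A new capacity for plurisubharmonic functions, Acta Math. 149 (1982), 1–40.

[BY] C. A. Berenstein and A. Yger, Analytic residue theory in the non-complete intersection case, J. Reine Angew. Math. 527 (2000), 203–235; preprint version, 1999.

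[CH] N. Coleff and M. Herrera, *Les courants résiduels associés à une forme méromorphe*, Lecture Notes in Math. 633, Springer, 1978.

[CMPT] T. Chinburg, L. Moret-Bailly, G. Pappas and M. Taylor, Finite morphisms to projective space and capacity theory, arXiv:1201.0678.

[De] J.-P. Demailly, *Complex analytic and differential geometry*, Institut Fourier, 2012.

[DM] L. van den Dries and C. Miller, Geometric categories and o-minimal structures, Duke Math. J. 84 (1996), 497–540.

[Fo] F. Forstnerič, On complete intersections, Ann. Inst. Fourier 51 (2001), 497–512.

[FR] O. Forster and K. J. Ramspott, Analytische Modulgarben und Endromisbündel, Invent. Math. 2 (1966), 145–170.

[Fu] W. Fulton, *Intersection theory*, Springer, 1984.

[GLL] O. Gabber, Q. Liu and D. Lorenzini, Hypersurfaces in projective schemes and a moving lemma, Duke Math. J. 164 (2015), 1187–1270.

[GR] H. Grauert and R. Remmert, *Theory of Stein spaces*, Springer, 1979.

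[Gra] H. Grauert, Analytische Faserungen über holomorph-vollständigen Räumen, Math. Ann. 135 (1958), 263–273.

[Gro] M. Gromov, Oka's principle for holomorphic sections of elliptic bundles, J. Amer. Math. Soc. 2 (1989), 851–897.

[Hi] M. Hickel, Une note à propos du Jacobien de $n$ fonctions holomorphes à l'origine de $\mathbf C^n$, Ann. Polon. Math. 94 (2008), 245–264.

[Ki] J. R. King, A residue formula for complex subvarieties, in *Proc. Carolina Conf. on Holomorphic Mappings and Minimal Surfaces*, Chapel Hill, 1970, 43–56.

[KS] M. Kashiwara and P. Schapira, *Sheaves on manifolds*, Springer, 1990.

[NR] D. G. Northcott and D. Rees, Reductions of ideals in local rings, Proc. Cambridge Philos. Soc. 50 (1954), 145–158.

[St] E. L. Stout, *Polynomial convexity*, Birkhäuser, 2007.

[Su] D. Sullivan, *Geometric topology: localization, periodicity and Galois symmetry*, Springer, 2005.
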